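\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\def\tr{\operatorname{tr}}
\def\Tor{\operatorname{Tor}}
\def\Sym{\operatorname{Sym}}
\def\Conf{\operatorname{Conf}}
\def\ad{\operatorname{ad}}
\def\Br{\operatorname{Br}}
\def\C{\mathbb C}
\def\Fq{\mathbb F_q}
\def\fB{\mathfrak B}
\def\fg{\mathfrak g}
\def\bb{\mathbf b}
\def\Vb{\overline{\mathcal V}}

\begin{document}

\title[Nearly square-root error terms for integral moments]{Nearly square-root error terms for integral moments of $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

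\begin{abstract}
We prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith, with essentially its conjectured error term, for a unitary family of $L$-functions over $\Fq[T]$. The family consists of the $m$th power residue symbols with squarefree conductor of degree $n$. Given a moment and $\delta>0$, once $m$ is large enough the error is bounded by the size of the family to the power $\frac12+\delta$, with $q$ fixed and $n\to\infty$. In particular this holds for $m=q-1$ over every sufficiently large finite field.

The geometric input is the vanishing of cohomology in all degrees more than about $\delta n$ above the middle, for a perverse sheaf from which the main terms have been removed. We deduce this from a classification of the odd root vectors of square zero in a contragredient Lie superalgebra.
\end{abstract}

\section{Introduction}

The conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, adapted to function fields in \cite{AK}, has two parts. It gives a main term for each integral moment of a family of $L$-functions, and it asserts that the error is about the square root of the size of the family. For Dirichlet characters ramified at one place, Sawin \cite{Saw} showed that both parts would follow for large $q$, up to a small loss in the exponent, if certain cohomology groups vanish outside a window of width $o(n)$ around the middle degree.

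For quadratic characters, a much weaker vanishing range has since been established \cite{BDPW,MPPR}. It gives the main term of every moment, for large $q$, with a small power saving. The second part of the conjecture is false for that family: the third moment has a secondary term with exponent $3/4$ \cite{Dia}, and higher moments are expected to have infinitely many secondary terms \cite{DT}. To our knowledge, no family has been shown to satisfy the second part, even approximately, for moments of high order.

In this paper we prove both parts, with an arbitrarily small loss in the exponent, for power residue symbols of large order.

\begin{defi}
Let $\chi:\Fq^\times\to\C^\times$ be a character of order $m$, extended by $\chi(0)=0$. Let $\mathcal H_n$ be the set of monic squarefree polynomials of degree $n$ in $\Fq[T]$. For $Q\in\mathcal H_n$ and $f$ monic, put $\chi_Q(f)=\chi\bigl(\prod_{f(w)=0}Q(w)\bigr)$, the roots being counted with multiplicity. This is the $m$th power residue symbol $(Q/f)$. If $m\nmid n$, then
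\[ \Lambda_Q(x)=\sum_{f\text{ monic}}\chi_Q(f)\,(x/\sqrt q)^{\deg f}=\det(1-x\Theta_Q) \]
for a unitary matrix $\Theta_Q$ of size $n-1$, and $\Lambda_Q(q^{-\alpha})=L(\frac12+\alpha,\chi_Q)$. The root number is $\epsilon_Q=\det(-\Theta_Q)$, so that $\epsilon_Q^{-1}\Lambda_Q(x)=x^{n-1}\overline{\Lambda}_Q(1/x)$.
\end{defi}

\begin{defi}
For $y=(y_1,\dots,y_r)$ and $z=(z_1,\dots,z_s)$, let
\[ \mathcal A(y;z)=\sum_{f_1,\dots,f_r,g_1,\dots,g_s}\ \prod_{\pi\mid fg}\frac{|\pi|}{|\pi|+1}\ \prod_{i}\Bigl(\frac{y_i}{\sqrt q}\Bigr)^{\deg f_i}\prod_{j}\Bigl(\frac{z_j}{\sqrt q}\Bigr)^{\deg g_j}. \]
Here $f=\prod f_i$ and $g=\prod g_j$, the sum is over monic polynomials such that $f/g$ is an $m$th power, $\pi$ denotes a monic prime, and $|\pi|=q^{\deg\pi}$. The series is continued meromorphically in Lemma~\ref{euler}.
\end{defi}

For a set $S$ of indices we write $x_S=\prod_{a\in S}x_a$.

\begin{theo}\label{main}
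Let $r,s\ge0$ with $k=r+s\ge1$, and let $\delta>0$. There is a constant $m_0=m_0(r,s,\delta)$ with the following property. Let $\Fq$ be any finite field and $\chi$ a character of $\Fq^\times$ of order $m\ge m_0$. Then for all $n\ge2$ not divisible by $m$, and all $x_1,\dots,x_k$ on the unit circle,
\begin{multline}\label{eq-main}
\frac1{q^n-q^{n-1}}\sum_{Q\in\mathcal H_n}\epsilon_Q^{-s}\prod_{a=1}^k\Lambda_Q(x_a)\\
=\sum_{\substack{S\subseteq\{1,\dots,k\}\\|S|=s}}x_S^{\,n-1}\,\mathcal A\bigl((x_a)_{a\notin S};(x_a^{-1})_{a\in S}\bigr)+O\bigl(q^{-(\frac12-\delta)n}\bigr).
\end{multline}
The sum over $S$ extends continuously across the poles of its terms. The implied constant depends only on $r,s,\delta$ and $q$.
\end{theo}

\begin{cor}\label{central}
Let $r\ge1$ and $\delta>0$. For every sufficiently large prime power $q$, and $\chi$ of order $q-1$, there is a polynomial $P_r$ of degree $r^2$ such that
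\[ \sum_{Q\in\mathcal H_n}\bigl|L(\tfrac12,\chi_Q)\bigr|^{2r}=(q^n-q^{n-1})P_r(n)+O\bigl(q^{(\frac12+\delta)n}\bigr) \]
for all $n$ not divisible by $q-1$.
\end{cor}

\begin{remark}
\begin{enumerate}
\item The main term in \eqref{eq-main} is the output of the recipe of \cite{CFKRS}. One applies the approximate functional equation, keeps the terms in which the root numbers cancel, replaces $\chi_Q(f)\overline{\chi_Q(g)}$ by its limiting mean, and completes the sums.
\item For these families, an asymptotic for the second moment with a power saving was obtained recently by Diaconu, Ion, Pa\c sol and Popa \cite{DIPP}. We know of no published asymptotic for all their higher moments at fixed $q$.
\item One should not expect the exponent $\frac12+o(1)$ for a fixed $m$. Gauss sums of order $m$ should produce secondary terms of size $q^{(\frac12+\frac1m)n}$, as they do for cubic characters \cite{Hong}. Theorem~\ref{main} says that the exponents of all secondary terms tend to $\frac12$ as $m$ grows. In particular no term with exponent $3/4$ survives. Our $m_0$ is not explicit.
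\item Our family is a tamely ramified counterpart of the one in \cite{Saw}, and Proposition~\ref{vanishing} takes the place of the vanishing hypothesis there, with a window of width $\delta n$. We do not prove that hypothesis for the wildly ramified family.
\end{enumerate}
\end{remark}

The proof has three steps.

First we remove the main terms. They correspond to poles of the generating series of the moments at $u=1/(qx_S)$, so we multiply that series by $\prod_S(1-(qx_Su)^m)$. We realize this multiplication geometrically. For each $S$ we choose a rational point $p_S$, and we modify the relevant sheaf along the divisor $Q(p_S)=0$ using Beilinson's maximal extension \cite{Bei}. Since the points are distinct, the modifications commute with one another and with Frobenius.

Next we extend the modified sheaf to non-squarefree $Q$ by intermediate extension. Its cohomology is then the homology of a Nichols algebra with coefficients in a module, and this module is built from copies of one explicit finite-dimensional module. A sieve brings us back to squarefree $Q$.

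Finally we prove a vanishing line of arbitrarily small slope for that homology. As the monodromy parameter tends to $1$, the Nichols algebra becomes the enveloping algebra of a Lie superalgebra. Homology far from the middle degree can then come only from odd elements $z$ with $[z,z]=0$. We show that the only such root vectors are one for each $S$, and these are exactly the ones we have removed. A tensor product argument shows that the vanishing line follows from finitely many vanishing statements, and these survive at all roots of unity of large order.

\begin{remark}
Several ingredients come from earlier work. The description of configuration spaces by quantum shuffle algebras is due to Ellenberg, Tran and Westerland \cite{ETW}, and to Hoang \cite{Hoa} when there are punctures. Its version for intermediate extensions is due to Kapranov and Schechtman \cite{KS2}, and was applied to multiple Dirichlet series by Sawin and Whitehead \cite{SW}. The link between the Burau representation and $\mathfrak{gl}(1|1)$ goes back to \cite{KaSa}, and the role of odd elements of square zero to Duflo and Serganova \cite{DS}.

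Ellenberg and Shusterman \cite{ES} and Ma \cite{Ma} extrapolate vanishing lines from finite ranges, and Ma obtains nearly square-root cancellation in this way for sums with no main term. Randal-Williams \cite{RW} studies stability of slope close to $1$ by successively killing stabilization maps. What is needed for the moment problem is to show that the maps predicted by the recipe are the only ones to kill.
\end{remark}

\section{Representation theory and algebraic geometry}

We fix $r,s$ and $k=r+s$. Let $\mathcal S$ be the set of $s$-element subsets of $\{1,\dots,k\}$, with a fixed ordering, and let $\kappa=|\mathcal S|$. The index $a$ always lies in $\{1,\dots,k\}$.

\subsection{A Nichols algebra}

In this subsection we state the algebraic vanishing theorem, and we describe the modules to which it will be applied.

Let $\alpha_0,\dots,\alpha_k$ be the basis of $\mathbb Z^{k+1}$. A weight $\gamma=n\alpha_0+\sum_a d_a\alpha_a$ has \emph{degree} $n$ and \emph{charge} $c=\sum_a d_a-sn$. Define a parity and a symmetric form by
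\[ p(\gamma)\equiv n+c \pmod 2,\qquad (\gamma,\gamma')=nc'+n'c. \]
Thus $(\alpha_0,\alpha_0)=-2s$, $(\alpha_0,\alpha_a)=1$ and $(\alpha_a,\alpha_{a'})=0$.

Let $\tau\in\C^\times$ and $t=\tau^2\neq\pm1$. Make $\mathbb Z^{k+1}$-graded vector spaces into a braided category using the bicharacter $(-1)^{p(\gamma)p(\gamma')}\tau^{(\gamma,\gamma')}$. Let $\fB$ be the Nichols algebra on generators $e_0,\dots,e_k$ of weights $\alpha_0,\dots,\alpha_k$. This is the quotient of the free algebra by the kernels of the quantum symmetrizers, or equivalently the subalgebra of the quantum shuffle algebra generated by the $e_i$. It is a braided Hopf algebra. All its modules will be graded, and they can be tensored together.

The elements $e_1,\dots,e_k$ generate an exterior algebra $E$, which is also a quotient of $\fB$. Let $K\subset\fB$ be the algebra of right coinvariants for $\fB\to E$, and let $\mathcal C$ be the braided category of graded Yetter--Drinfeld modules over $E$. We use the following standard facts \cite[\S13.2]{HS}. The algebra $\fB$ is the smash product $K\#E$. The algebra $K$ is the Nichols algebra in $\mathcal C$ of its degree one part $M$. The space $M$ has the basis
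\[ \xi_A=\ad(e_{a_1})\cdots\ad(e_{a_j})e_0,\qquad A=\{a_1<\dots<a_j\}\subseteq\{1,\dots,k\}. \]
A $K$-module in $\mathcal C$ is a $\fB$-module, compatibly with tensor products. For any $\fB$-module $V$ we have $\fB\otimes_KV\cong V\otimes E$, and hence
\begin{equation}\label{shapiro}
\Tor^K_i(\C,V)=\Tor_i^{\fB}(\C,V\otimes E).
\end{equation}

For $S\in\mathcal S$, let $E_S=E/(e_a:a\notin S)$ and $e_S=\prod_{a\in S}e_a$. Define
\[ X_S=E_Sw\oplus E_Sw', \]
where $w$ has weight $0$, $w'$ has the weight of $\xi_S$, and $e_0$ sends $e_Sw$ to $w'$ and kills the other monomials. This is a $\fB$-module. Indeed the degree one part of $\fB$ has dimension $4^k$, so the only relations of $\fB$ in degree at most one are those of $E$. Put $X=\bigotimes_{S\in\mathcal S}X_S$.

\begin{theo}\label{algebraic}
For each $\delta>0$ there is a constant $C$ such that, for all but finitely many $\tau$, the degree $n$ part of $\Tor_i^K(\C,X)$ vanishes whenever $i>\delta n+C$.
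\end{theo}

The proof is given in Section~\ref{verification}.

Put $\eta=(-1)^{s+1}\tau$. The Burau representation of the braid group $\Br_N$ on $\C^N$ is given by
\[ \sigma_iv_i=(1-t)v_i+\eta v_{i+1},\qquad \sigma_iv_{i+1}=\eta v_i,\qquad \sigma_i v_j=v_j\quad(j\ne i,i+1). \]
Each $\sigma_i$ is a reflection with determinant $-t$. The invariant vectors are the multiples of $v=\sum\eta^{i-1}v_i$, and the invariant linear forms are the multiples of $v^*=\sum\eta^{i-1}v_i^*$. We let $\sigma_i$ act on $M^{\otimes N}$ by \emph{minus} the braiding of $\mathcal C$.

\begin{lemma}\label{burau}
We have $M^{\otimes N}\cong(\wedge^*\C^N)^{\otimes k}\otimes\det^{-s}$ as representations of $\Br_N$. The element $e_a$ acts by wedge product with $v$ in the $a$th factor, and the coaction of $E$ is given by contractions with $v^*$.
\end{lemma}

\begin{proof}
Identify $M^{\otimes N}$ with the exterior algebra on vectors $v_{i,a}$, sending $\xi_A$ in position $i$ to $\bigwedge_{a\in A}v_{i,a}$. By induction on $|A|$, the coaction is
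\[ \xi_A\mapsto\sum_{A'\subseteq A}\pm(1-t)^{|A'|}e_{A'}\otimes\xi_{A\setminus A'}, \]
with the sign of the shuffle $(A',A\setminus A')$. The bicharacter on the weights of $\xi_A,\xi_B$ equals $-(-t)^{-s}\eta^{|A|+|B|}(-1)^{|A||B|}$. So the braiding sends $\xi_A\otimes\xi_B$ to
\[ -(-t)^{-s}\bigwedge_{a\in A}\bigl((1-t)v_{1,a}+\eta v_{2,a}\bigr)\wedge\bigwedge_{a\in B}\eta v_{1,a}, \]
which gives the first claim. Moving $e_a$ past $\xi_A$, in either direction, gives the factor $\eta(-1)^{|A|}$. This gives the other two claims.
\end{proof}

For $S\in\mathcal S$ and $b\ge1$ we define a quotient $W^S_b$ of $M^{\otimes b}=(\wedge^*\C^b)^{\otimes k}$. In the $a$th factor, take the largest quotient on which $\Br_b$ acts trivially if $a\notin S$, and the largest on which it acts by $\det$ if $a\in S$. By Lemma~\ref{burau}, $W_b^S$ is an object of $\mathcal C$. The quotient map $M\otimes W^S_b\to W^S_{b+1}$ makes
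\[ R^S_b=W^S_b\oplus W^S_{b+1} \]
into a $K$-module in $\mathcal C$.

\begin{lemma}\label{local-module}
The $\fB$-module $R_b^S$ has a filtration whose quotients are copies of $X_S$ with shifted weights.
\end{lemma}

\begin{proof}
Each tensor factor of $W_b^S$ is two-dimensional. For $a\notin S$ it lies in exterior degrees $0$ and $1$, and the quotient map in degree $1$ is $v^*$. For $a\in S$ it lies in exterior degrees $b-1$ and $b$, and the quotient map in degree $b-1$ is $\omega\mapsto v\wedge\omega$. So $e_a$ acts freely when $a\in S$.

Filter $R_b^S$ by the total exterior degree in the factors with $a\notin S$. The graded module is a direct sum of pieces, each consisting of two free $E_S$-modules of rank one. The element $e_0=\xi_\emptyset$ acts through the inclusion $\C^b\to\C^{b+1}$ of the last $b$ coordinates. It kills every vector having degree $b-1$ in a factor with $a\in S$. It is nonzero on the remaining line of the first free module, because all coordinates of $v$ and $v^*$ are nonzero. So each piece is a shift of $X_S$.
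\end{proof}

\subsection{$L$-functions and perverse sheaves}

In this subsection we construct the perverse sheaf whose cohomology we will bound. Assume $m\ge3$ and $q\ge\kappa$. Fix a prime $\ell\nmid q$ and identify $\overline{\mathbb Q}_\ell$ with $\C$.

Let $\Sym^N$ be the space of monic polynomials of degree $N$, and $j:\Conf_N\to\Sym^N$ the inclusion of the squarefree locus. Suppose $m\nmid N$. Let $L$ be the lisse sheaf on $\Conf_N$ whose stalk at $G$ is $H^1_c(\mathbb A^1_{\overline{\mathbb F}_q},\mathcal L_\chi(G))(\frac12)$, where $\mathcal L_\chi$ is the Kummer sheaf. It is pure of weight $0$, with Frobenius $\Theta_G$. Over $\C$, the dual $L^\vee$ is the reduced Burau representation at a primitive $m$th root of unity $t$ \cite{McM}. Since $t^N\ne1$, the sum $L^\vee\oplus\C$ is the Burau representation defined above.

Put $\mathcal V=(\wedge^*L)^{\otimes k}\otimes(\det L)^{-s}$. It is graded by tuples $d\in\mathbb N^k$. For $\mathcal V$ and the graded objects built from it, write
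\[ \tr_x=(-1)^{s(N-1)}\sum_d\prod_a(-x_a)^{d_a}\cdot(\text{trace of Frobenius in degree }d). \]
Then $\tr_x\mathcal V_G=\epsilon_G^{-s}\prod_a\Lambda_G(x_a)$.

Choose distinct points $p_S\in\Fq$ for $S\in\mathcal S$. For a tuple $\bb=(b_S)$ of positive integers, put $P^\bb=\prod_S(T-p_S)^{b_S}$, and write $P=\prod_S(T-p_S)$. Consider a point $G=QP^\bb$ of $\Sym^N$ with $Q$ squarefree and prime to $P$. Let $L_{\mathrm{gen}}$ be the stalk of $L$ at the generic point of the strict localization at $G$.

Let $L_S^{\mathrm{inv}}\subseteq L_{\mathrm{gen}}$ be the kernel of restriction to the Milnor fibre at $p_S$. Let $L_S^{\mathrm{van}}$ be the annihilator of the corresponding subspace of $L_{\mathrm{gen}}^\vee$. Over $\C$ these are the invariants of the local braid group $\Br_{b_S}$ and the span of its vanishing cycles. They have codimension $b_S-1$ and dimension $b_S-1$ respectively. The spaces $L_S^{\mathrm{van}}$ are independent, and $L_S^{\mathrm{van}}\subseteq L_{S'}^{\mathrm{inv}}$ for $S\ne S'$. Define
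\[ U_a=\det\Bigl(\sum_{S\ni a}L_S^{\mathrm{van}}\Bigr)\wedge\ \wedge^*\Bigl(\bigcap_{S\not\ni a}L_S^{\mathrm{inv}}\Bigr)\subseteq\wedge^*L_{\mathrm{gen}},\qquad
\Vb_G=\bigotimes_aU_a\otimes(\det L_{\mathrm{gen}})^{-s}. \]
Over $\C$, the space $U_a$ is the subspace on which each $\Br_{b_S}$ acts by $\det$ if $a\in S$ and trivially if $a\notin S$.

The exact sequences of vanishing cycles identify
\[ L_a=\bigcap_{S\not\ni a}L_S^{\mathrm{inv}}\Big/\sum_{S\ni a}L_S^{\mathrm{van}} \]
with $H^1_c(\mathbb A^1,-)(\frac12)$ of $\mathcal L_\chi(G)$, extended across $p_S$ by zero if $a\notin S$ and by derived direct image if $a\in S$. Likewise $L_*=L_{\mathrm{gen}}/\sum_SL_S^{\mathrm{van}}$ corresponds to the derived direct image at every $p_S$. Each $S$ has $s$ elements, so the determinants of the $L_S^{\mathrm{van}}$ cancel, and
\begin{equation}\label{stalk}
\Vb_G\cong\bigotimes_a\wedge^*L_a\otimes(\det L_*)^{-s},
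\end{equation}
with the $a$th grading shifted by $\sum_{S\ni a}(b_S-1)$. In particular the local monodromy acts trivially on $\Vb_G$. The spaces $\Vb_G$ increase under generization. So they define a subsheaf $\Vb$ of the restriction of $j_*\mathcal V$ to the locus of such $G$. It has weights at most $0$ by \cite[1.8.9]{Del}.

\begin{lemma}\label{trace}
Let $G=QP^\bb$ be defined over $\Fq$. Let $\Lambda$ and $\epsilon$ be the $L$-function and root number of the primitive character attached to $G$. When $m\mid b_S$, let $\theta_S$ be the value of this character at $p_S$. Then
\[ \tr_x\Vb_G=\epsilon^{-s}\prod_a\Lambda(x_a)\prod_{S:\ m\nmid b_S}x_S^{b_S-1}\prod_{S:\ m\mid b_S}x_S^{b_S}\,\mathcal E_S(\theta_S), \]
where $\mathcal E_S(\theta)=\prod_{a\notin S}(1-q^{-1/2}\theta x_a)\prod_{a\in S}(1-q^{-1/2}\theta^{-1}x_a^{-1})$.
\end{lemma}

\begin{proof}
Use \eqref{stalk}. If $m\nmid b_S$, the two extensions at $p_S$ agree with the primitive one. If $m\mid b_S$, extension by zero adds the Frobenius eigenvalue $q^{-1/2}\theta_S$, and derived direct image adds $q^{1/2}\theta_S$. For $a\in S$, one factor of $(\det L_*)^{-1}$ then turns $1-q^{1/2}\theta_Sx_a$ into $x_a(1-q^{-1/2}\theta_S^{-1}x_a^{-1})$.
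\end{proof}

For $\nu\in\mathbb Z/m$, let $\mathcal K_\nu$ be the cone of a morphism on $\mathbb A^1$ from the skyscraper $\overline{\mathbb Q}_\ell(-1)[-2]$ at $0$ to the extension by zero of $\mathcal L_{\chi^\nu}$. We take the morphism given by the Kummer class of the coordinate if $\nu=0$, and the zero morphism otherwise. Thus $\mathcal K_0[1]$ is Beilinson's maximal extension of the constant sheaf. The trace function of $\mathcal K_\nu$ is $\chi^\nu$ away from $0$ and $-q$ at $0$.

Fix $n\ge0$, a tuple $\bb$ with $N=n+\sum b_S$ not divisible by $m$, and a tuple $\nu=(\nu_S)$. Let $\mathcal K=\bigotimes_S\mathcal K_{\nu_S}(p_S-z)$ on the line with coordinate $z$. Let $\mathcal K^{(n)}$ be the descent of $\mathcal K^{\boxtimes n}$ to $\Conf_n$. Pull $\Vb$ back to $\Conf_n$ along $Q\mapsto QP^\bb$, noting that $Q$ is now allowed to vanish at the points $p_S$.

Stratify $\Conf_n$ by the set $J$ of those $S$ with $Q(p_S)=0$. The complex $\Vb\otimes\mathcal K^{(n)}[n]$ is an iterated extension of extensions by zero from these affine strata. The term for $J$ is a lisse sheaf of weights at most $2|J|$, placed in degree $|J|-n$. So the complex is perverse of weights at most $n+\kappa$.

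\begin{defi}
Let $Y\subseteq\Sym^n$ be the open set of polynomials with no multiple root at any $p_S$. Let $\mathcal F$ be the intermediate extension of $\Vb\otimes\mathcal K^{(n)}[n]$ from $\Conf_n$ to $Y$.
\end{defi}

As a perverse quotient of the extension by zero, $\mathcal F$ has weights at most $n+\kappa$ \cite[5.3.1]{BBD}. Put
\[ Z_\nu(n,\bb)=\sum_{\substack{Q\in\mathcal H_n\\(Q,P)=1}}\ \prod_S\chi(Q(p_S))^{\nu_S}\cdot\tr_x\Vb_{QP^\bb}, \]
with $Z_\nu=0$ for $n<0$. Let $\mathsf T_S$ be the shift operator that lowers $n$ by one and raises $b_S$ by one. Summing over the strata gives
\begin{equation}\label{koszul}
(-1)^n\sum_{Q\in\mathcal H_n}\tr_x\mathcal F_Q=\prod_{S}(1-q\zeta_S\mathsf T_S)\,Z_\nu(n,\bb),
\end{equation}
where $\zeta_S=\prod_{S'\ne S}\chi(p_{S'}-p_S)^{\nu_{S'}}$ is an $m$th root of unity.

\subsection{Cohomology vanishing and Betti number bounds}

Let $D$ be a monic polynomial over $\overline{\mathbb F}_q$, prime to $P$, all of whose roots are multiple. We allow $D=1$. Let $\omega(D)$ be the number of distinct roots of $D$, and let $Y_D\subseteq Y_{\overline{\mathbb F}_q}$ be the locus of products $DQ'$ with $Q'$ prime to $D$.

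\begin{prop}\label{vanishing}
For each $\delta>0$ there are constants $m_1$ and $C$, depending only on $r,s,\delta$, such that if $m\ge m_1$ then
\[ H^i_c(Y_D,\mathcal F)=0\qquad\text{for } i>\delta n+C-2\omega(D). \]
Moreover $\sum_i\dim H^i_c(Y_D,\mathcal F)\le C_k^{\,n+1}$, with $C_k$ depending only on $k$.
\end{prop}

We need two lemmas.

\begin{lemma}\label{lift}
The groups $H^i_c(Y_D,\mathcal F)$ have the same dimensions as the analogous groups over $\C$.
\end{lemma}

\begin{proof}
Lift the $p_S$ and the roots of $D$ to disjoint sections of $\mathbb A^1$ over the Witt vectors $\mathcal O$ of $\overline{\mathbb F}_q$. Stratify each power of $\mathbb P^1_{\mathcal O}$ according to which coordinates equal each other, one of these sections, or $\infty$. Each stratum is the complement of a relative normal crossings divisor in its Fulton--MacPherson compactification. That compactification, with its boundary, is a relative normal crossings fibration over each stratum in its image. Lisse sheaves on the strata are tame, since $\mathcal O$ has generic characteristic zero.

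Consider the complexes whose cohomology sheaves are lisse on the strata. By \cite[Th.~finitude, Appendice]{SGA}, direct image and extension by zero along inclusions of unions of strata preserve this class and commute with base change on $\mathcal O$. Also, such a complex has the same compactly supported cohomology on the two geometric fibres.

The sheaves $L$ and $\mathcal K$ are defined over $\mathcal O$. The subspaces $L_S^{\mathrm{inv}}$ and $L_S^{\mathrm{van}}$ are determined by stalks of $j_*L$ and $j_*L^\vee$. Intermediate extension is a composite of direct images and truncations. So the version of $\mathcal F$ with ordered roots belongs to this class, and we recover $\mathcal F$ by taking invariants under the symmetric group.
\end{proof}

Let $\mathcal I_j$ be the intermediate extension to $\Sym^j\C$ of the local system dual to $M^{\otimes j}$, placed in degree $-j$. The next lemma is a form of the theorem of \cite{KS2}.

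\begin{lemma}\label{columns}
The cohomology $H^*_c(\Sym^j\mathbb R,\mathcal I_j)$ is concentrated in degree $0$. Its dual embeds in $H^0_c(\Conf_j\mathbb R,\mathcal I_j)^*=M^{\otimes j}$ as the degree $j$ part $K_j$ of $K$, viewed inside the quantum shuffle algebra of $M$. For $j\ge2$, the stalk of $\mathcal I_j$ at $0$ lies in degrees at most $-2$ and has total dimension at most $2^{(k+1)j}$.
\end{lemma}

\begin{proof}
For a perverse sheaf on $\C^j$ that is smooth along a complexified real arrangement, the cohomology with support in $\mathbb R^j$ is concentrated in one degree \cite[Prop.~4.9]{KS1}. Dually, $H^*_c(\mathbb R^j,-)$ is concentrated in degree $0$ on such sheaves and is exact. Apply this to the braid arrangement and take $S_j$-invariants. Since $\mathcal I_j$ is a quotient of the extension by zero, we obtain the first claim and a subspace $K'_j\subseteq M^{\otimes j}$.

Now push forward with compact supports along the real part map $\Sym^j\C\to\Sym^j\mathbb R$, and take cellular chains. For the extension by zero this gives the Fox--Neuwirth complex, which is the bar complex of the quantum shuffle algebra \cite{ETW}. By naturality $K'$ is a subalgebra, and $H^i_c(\Sym^j\C,\mathcal I_j)$ is dual to the degree $j$ part of $\Tor_i^{K'}(\C,\C)$.

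Because $\mathcal I_j$ is conic, this group is the costalk at $0$. For $j\ge2$, the support conditions along the small diagonal, which is a line, put the costalk in degrees at least $2$ and the stalk in degrees at most $-2$. So $K'$ is generated by $M$, which means $K'=K$. The dimension bound comes from the bar complex of the Verdier dual.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{vanishing}]
By Lemma~\ref{lift} we work over $\C$. Choose $m_1$ so that no square root of a primitive $m$th root of unity with $m\ge m_1$ is exceptional in Theorem~\ref{algebraic}.

\emph{Step 1: local structure.} Replace $L$ by $L\oplus\C$. This replaces $\mathcal F$ by a sum of $2^k$ copies of itself. By Lemma~\ref{burau} the dual of $\mathcal V$ is now $M^{\otimes N}$. The dual of a stalk of $\Vb$ is obtained by replacing the $b$ tensor factors belonging to a root of multiplicity $b$ at $p_S$ by their quotient $W_b^S$.

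Braids supported in disjoint discs act on disjoint sets of tensor factors. So locally on $Y$, the complex $\mathcal F$ is an external product of a vector space, sheaves $\mathcal I_j$ for the roots away from the $p_S$, and complexes on discs around those $p_S$ that are roots.

Pass to the perverse cohomology sheaves of $\mathcal F|_{Y_D}$. This replaces each root of $D$, of multiplicity $j$, by a puncture labelled by the dual of some $\mathcal H^{i}(\mathcal I_j)_0$ with $i\le-2$. The label is an object of $\mathcal C$, and the monodromy around it is given by the braiding of $\mathcal C$. Indeed it is obtained by applying an additive functor to the $\Br_j$-representation $M^{\otimes j}$, and $\Br_j$ commutes with the action and coaction of $E$.

It therefore suffices to prove vanishing for $i>\delta n+C$ when each root of $D$ is a puncture labelled by a finite-dimensional object of $\mathcal C$. Let $n'\le n$ be the number of points that still move.

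\emph{Step 2: boundary arcs.} Let $U$ be the complement in $\C$ of the $p_S$ and the roots of $D$. Form a surface $\widehat U$ by adding to $U$, for each $S$, an open arc of the circle of directions at $p_S$. The rank one local system $\mathcal K|_U$ extends to $\widehat U$.

Away from $D$, the direct image with compact supports of this extension to $\C$ is $\mathcal K$. To see this, note that an arc has compactly supported cohomology $\C[-1]$. So near $p_S$ the direct image is the cone of a morphism from the skyscraper $\C[-2]$ to the extension by zero. Such morphisms form the first cohomology group of a punctured disc. This group is zero if $\nu_S\ne0$. If $\nu_S=0$ it is one-dimensional, and our morphism is nonzero because adding the arc kills $H^2_c$.

By Step 1 and the projection formula, we may thus compute cohomology on the space of divisors of degree $n'$ on $\widehat U$ having at most one point on each arc. The dual stalk has a factor $W^S_{b_S}$ when the arc at $p_S$ is vacant, and a factor $W^S_{b_S+1}$ when it is occupied.

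\emph{Step 3: cells.} Cut $\C$ along a properly embedded ray that starts at one of the $p_S$ and passes through all the punctures. Place all the arcs on the same side of the ray. This presents $\widehat U$ as an open half-plane together with disjoint open intervals of its boundary line. Some of these intervals are the arcs. The others are glued in pairs, to form the segments of the ray between punctures, which we call cuts.

Distance to the boundary line maps our space of divisors to $\Sym^{n'}[0,\infty)$. Push forward with compact supports. Consider a divisor with multiplicities $j_1,\dots,j_i$ at positive points, listed from the farthest to the nearest, and multiplicity $j_0$ at $0$. By Lemma~\ref{columns} and the K\"unneth formula, the stalk there lies in degree $0$ and is dual to
\[ K_{j_1}\otimes\dots\otimes K_{j_i}\otimes\mathcal N_{j_0}. \]
Here $\mathcal N$ is the tensor product, in the order along the ray, of a copy of $K$ for each cut, the label of each root of $D$, and $R^S_{b_S}$ for each arc. It is graded by the number of moving points.

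These divisors form a cell of dimension $i$. Its faces arise when two adjacent columns merge, or when the nearest column reaches the boundary. For the extension by zero from the locus of distinct points, the face maps are the Fox--Neuwirth maps, which are signed sums over shuffles. Our complex is a subcomplex of that one, by Lemma~\ref{columns}. So the first kind of face is multiplication in $K$, and the second kind makes $\mathcal N$ a $K$-module. Hence $H^i_c$ is dual to the degree $n'$ part of $\Tor_i^K(\C,\mathcal N)$.

There are at most $\kappa+n$ cuts, and $\dim K_j\le2^{kj}$, $\dim R^S_b=2^{k+1}$. Counting cells and using the bound for the labels in Lemma~\ref{columns} gives the Betti number bound.

\emph{Step 4: the module.} The algebra $K$ is generated by $M$, which acts on $\mathcal N$ by letting one point land on a cut or on a vacant arc. Filter $\mathcal N$ by the number of points on the cuts. In the graded module only landings on arcs remain. Such a landing braids $M$ past the preceding tensor factors and then applies $M\otimes W^S_{b_S}\to W^S_{b_S+1}$. It does so up to a nonzero constant, coming from signs and from $\mathcal K|_U$, which we remove by rescaling $W^S_{b_S+1}$.

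So the graded module is a direct sum of tensor products in $\mathcal C$ of the modules $R^S_{b_S}$ with modules on which $K$ acts trivially. We may choose the ray so that the $R^S_{b_S}$ appear in the fixed order on $\mathcal S$.

Any finite-dimensional $\fB$-module has a filtration with one-dimensional quotients, and tensoring with a one-dimensional module only shifts the grading, up to isomorphism. With Lemma~\ref{local-module}, this shows that the graded module has a filtration whose quotients are copies of $X$, shifted by nonnegative numbers of moving points. Theorem~\ref{algebraic} now gives vanishing for $i>\delta n'+C$.
\end{proof}

\section{Analysis of the main term}

In this section we show that an approximate linear recurrence for the moments forces the main term to be the predicted one. For $m\nmid n$ put
\[ \mathcal M_n(x)=\sum_{Q\in\mathcal H_n}\epsilon_Q^{-s}\prod_a\Lambda_Q(x_a),\qquad \Pi(u)=\prod_{S\in\mathcal S}\bigl(1-(qx_Su)^m\bigr). \]

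\begin{lemma}\label{euler}
Let $m\ge3$. The function $\mathcal A(y;z)\prod_{i,j}(1-y_iz_j)$ is holomorphic in a neighbourhood of the closed unit polydisc, and is positive at $(1,\dots,1)$. If all $|y_i|,|z_j|<q^{-1/2}$, then
\[ \lim_{n\to\infty}\frac1{q^n-q^{n-1}}\sum_{Q\in\mathcal H_n}\prod_i\Lambda_Q(y_i)\prod_j\overline\Lambda_Q(z_j)=\mathcal A(y;z). \]
\end{lemma}

\begin{proof}
The series $\mathcal A$ is an Euler product. For a small $\varepsilon>0$ and $|y_i|,|z_j|\le q^{\varepsilon}$, its factor at $\pi$ is
\[ 1+|\pi|^{-1}\sum_{i,j}(y_iz_j)^{\deg\pi}+O(|\pi|^{-5/4}). \]
Since $\prod_\pi(1-w^{\deg\pi}/|\pi|)=1-w$, the first claim follows.

For fixed $f,g$, the function $\psi(Q)=\chi_Q(f)\overline{\chi_Q(g)}$ is a Dirichlet character in $Q$, and it is principal exactly when $f/g$ is an $m$th power. Its sum over squarefree $Q$ has generating series $L(u,\psi)/L(u^2,\psi^2)$. So its mean over $\mathcal H_n$ tends to $\prod_{\pi\mid fg}|\pi|/(|\pi|+1)$ in the principal case and to $0$ otherwise. Dominated convergence gives the second claim.
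\end{proof}

\begin{lemma}\label{residues}
Let $0<\delta<\frac14$ and $0<n_1<m$, and put $\mathcal Z(u)=\sum_{n\equiv n_1\bmod m}\mathcal M_n(x)u^n$. Suppose that the coefficient of $u^n$ in $\Pi(u)\mathcal Z(u)$ is $O(q^{(\frac12+\delta)n})$, uniformly for $x$ on the unit torus. Then \eqref{eq-main} holds for $n\equiv n_1\bmod m$, with $2\delta$ in place of $\delta$.
\end{lemma}

\begin{proof}
Let $\rho=q^{-1/2-2\delta}>q^{-1}$. The function $\Pi\mathcal Z$ is holomorphic and uniformly bounded for $|u|\le\rho$, and $\Pi$ is bounded away from zero on $|u|=\rho$. Suppose first that the $x_S^m$ are distinct. Since $u^{-n_1}\mathcal Z$ is a function of $u^m$, Cauchy's formula gives
\begin{equation}\label{cauchy}
\mathcal M_n=\sum_Sc_S\,(qx_S)^n+\frac1{2\pi i}\oint_{|u|=\rho}\frac{\mathcal Z(u)\,du}{u^{n+1}},\qquad c_S=\frac{(\Pi\mathcal Z)(1/(qx_S))}{\prod_{S'\ne S}\bigl(1-(x_{S'}/x_S)^m\bigr)}.
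\end{equation}
The integral is continuous on the whole torus and is $O(\rho^{-n})$. It remains to compute $c_S$.

Put $y=(x_a)_{a\notin S}$, $z=(x_a^{-1})_{a\in S}$ and $w=x_Su$. By the functional equation,
\[ x_S\mathcal Z=\sum_{n\equiv n_1}w^n\sum_{Q\in\mathcal H_n}\prod_i\Lambda_Q(y_i)\prod_j\overline\Lambda_Q(z_j). \]
Each $x_{S'}/x_S$ with $S'\ne S$ is a nonconstant monomial in $y,z$. So the coefficient of $w^n$ in $x_S\Pi\mathcal Z$ is a polynomial in $y,z$, and by the maximum principle its bound on the torus holds on the closed unit polydisc. Hence the value of $x_S\Pi\mathcal Z$ at $w=1/q$ is holomorphic on the open polydisc and continuous on its closure.

For small $y,z$, the only poles of $x_S\mathcal Z$ with $|w|\le1/q$ are those with $(qw)^m=1$. Lemma~\ref{euler} then gives $x_Sc_S=(1-q^{-1})\mathcal A(y;z)$. By analytic continuation and continuity, this remains true on the torus away from the poles. So \eqref{cauchy} gives \eqref{eq-main} on a dense subset of the torus. It also shows that the main term extends continuously, and the estimate then holds everywhere.
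\end{proof}

\section{Conclusion}

\begin{lemma}\label{twisted}
For each $\delta>0$, if $m$ is large enough in terms of $r,s,\delta$, then
\[ \prod_S(1-q\zeta_S\mathsf T_S)\,Z_\nu(n,\bb)=O\bigl(q^{(\frac12+\delta)n}\bigr) \]
uniformly in $\nu$, in $\bb$ with $m\nmid n+\sum b_S$, and in $x$ on the unit torus.
\end{lemma}

\begin{proof}
Apply inclusion--exclusion to the set of primes whose square divides $Q$. This gives
\[ \sum_{Q\in\mathcal H_n}\tr_x\mathcal F_Q=\sum_D(-1)^{\#\{\pi\mid D\}}\sum_{Q\in Y_D(\Fq)}\tr_x\mathcal F_Q, \]
where $D$ runs over the squarefull monic polynomials in $\Fq[T]$ that are prime to $P$ and have degree at most $n$.

By \cite[3.3.1]{Del}, the weights of $H^i_c(Y_D,\mathcal F)$ are at most $n+\kappa+i$. Apply the trace formula to each graded piece of $\mathcal F$, and use Proposition~\ref{vanishing}. The inner sum is then at most
\[ C_k^{\,n+1}q^{(n+\kappa+\delta n+C)/2}\,q^{-\omega(D)}. \]
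There are at most $q^\omega$ radicals of degree $\omega$, and at most $2^n$ choices of exponents for each. So $\sum_Dq^{-\omega(D)}\le(n+1)2^n$. Since $q>m$, we have $4C_k\le q^{\delta/2}$ once $m$ is large. The lemma follows from \eqref{koszul}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume $\delta<\frac14$. Since $\zeta_S^m=1$, the operator $\prod_S(1-q\zeta_S\mathsf T_S)$ divides $\prod_S(1-q^m\mathsf T_S^m)$. By Lemma~\ref{trace}, raising $b_S$ by $m$ multiplies $Z_\nu$ by $x_S^m$. So Lemma~\ref{twisted} shows that, for fixed $\nu$ and $\bb$, the coefficients of
\begin{equation}\label{recurrence}
\Pi(u)\sum_{n:\ m\nmid n+\sum b_S}Z_\nu(n,\bb)u^n
\end{equation}
are $O(q^{(\frac12+\delta)n})$.

Write $Q\in\mathcal H_n$ as $Q'\prod_{S\in J}(T-p_S)$ with $Q'$ prime to $P$. Let $\bb_J$ have entries $1$ for $S\in J$ and $m$ for $S\notin J$. The primitive character attached to $Q'P^{\bb_J}$ is $\chi_Q$, so Lemma~\ref{trace} gives
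\[ \epsilon_Q^{-s}\prod_a\Lambda_Q(x_a)=\tr_x\Vb_{Q'P^{\bb_J}}\prod_{S\notin J}x_S^{-m}\,\mathcal E_S\bigl(\chi(Q(p_S))\bigr)^{-1}. \]
On the torus we have $|\mathcal E_S|\ge(1-q^{-1/2})^k$. Expand $\mathcal E_S^{-1}$ in characters of the group of $m$th roots of unity. This expresses $\mathcal M_n$ as a linear combination of the $Z_\nu(n-|J|,\bb_J)$, with coefficients that are bounded and independent of $n$.

The bound for \eqref{recurrence} therefore gives the hypothesis of Lemma~\ref{residues} for each nonzero residue class $n_1$. Replacing $\delta$ by $\delta/2$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{central}]
Take $s=r$ and all $x_a=1$, so that the summand is $|L(\frac12,\chi_Q)|^{2r}$. By Lemma~\ref{euler}, each term of the main term is $x_S^{n-1}$ times a holomorphic function, nonzero at $(1,\dots,1)$, divided by $\prod_{a\notin S,\,a'\in S}(1-x_a/x_{a'})$. The argument of \cite[Lemma~3.7]{Saw} shows that the value of such a sum at $(1,\dots,1)$ is a polynomial in $n$ of degree $r^2$.
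\end{proof}

\section{Verification of the vanishing theorem}\label{verification}

It remains to prove Theorem~\ref{algebraic}. We first treat the limit $\tau=1$.

\subsection{Odd elements of square zero}

Let $\fg$ be the contragredient Lie superalgebra with Cartan matrix $((\alpha_i,\alpha_j))$, parity $p$ and generators $e_i,f_i$ \cite[Ch.~5]{Mus}. It has a nondegenerate invariant form pairing the root spaces of $\gamma$ and $-\gamma$. For $z,z'$ in these two root spaces we have $[z,z']=(z,z')h_\gamma$, where $h_\gamma$ acts on the root space of $\gamma'$ by $(\gamma,\gamma')$.

Write $\fg=\bigoplus\fg_n$ for the grading by degree. Since $(\alpha_a,\alpha_{a'})=0$, the part $\fg_0$ is spanned by the Cartan subalgebra and the $e_a,f_a$. So the charges occurring in $\fg_0$ are $0$ and $\pm1$. The part $\fg_1$ has the basis $\xi_A$, defined as before; these are nonzero because $[f_a,\xi_A]=\pm\xi_{A\setminus a}$ for $a\in A$. The vector $\xi_A$ has charge $|A|-s$. Let $\phi_A$ be the dual basis of $\fg_{-1}$. The subalgebra $\mathfrak m=\fg_{>0}$ is generated by $\fg_1$, and $\fg_{<0}$ is generated by $\fg_{-1}$.

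\begin{prop}\label{square-zero}
Let $z\in\mathfrak m$ be a nonzero odd root vector with $[z,z]=0$. Then $z$ is a multiple of $\xi_S$ for some $S\in\mathcal S$.
\end{prop}

\begin{proof}
Let $z$ have weight $\gamma$ and degree $n$. We have $(\ad z)^2=0$. Applying this to the root space of $-\gamma$ gives $(\gamma,\gamma)=0$, so $\gamma$ has charge $0$. This settles the case $n=1$. Suppose $n\ge2$.

We first observe that
\begin{equation}\label{swap}
[\phi_A,z]\ne0\quad\Longrightarrow\quad[\xi_A,z]=0.
\end{equation}
Indeed, choose a root vector $\psi$ with $([\phi_A,z],\psi)\ne0$. By invariance of the form, $[z,\psi]$ is a nonzero multiple of $\xi_A$. It commutes with $z$ because $(\ad z)^2=0$.

Next we show that $[\phi_A,z]=0$ whenever $c=|A|-s$ is nonzero. If not, then $[\xi_A,z]=0$ by \eqref{swap}. Put $z_j=(\ad\phi_A)^jz$. The element $[\xi_A,\phi_A]$ acts on $z_i$ by $c(n-2i)$. Hence
\[ [\xi_A,z_j]=c\sum_{i=0}^{j-1}(\pm1)^{j-1-i}(n-2i)\,z_{j-1}, \]
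with the plus sign if $\xi_A$ is even and the minus sign if it is odd. In the even case the sum is $j(n-j+1)$. In the odd case it is $-j$ for even $j$ and $n-j+1$ for odd $j$. None of these vanishes for $1\le j\le n$, so $z_n\ne0$. But $z_n$ lies in $\fg_0$ and has charge $-nc$, which is impossible as $|nc|\ge2$.

The element $z$ does not commute with the whole root space of $-\gamma$, so it does not commute with all of $\fg_{-1}$. Thus $[\phi_S,z]\ne0$ for some $S\in\mathcal S$, and then $[\xi_S,z]=0$. Put $u_a=f_a$ for $a\notin S$ and $u_a=e_a$ for $a\in S$. Let $S\triangle a$ be $S$ with $a$ added or removed. Up to nonzero constants,
\[ [u_a,\phi_S]=\phi_{S\triangle a},\qquad [\xi_S,\phi_{S\triangle a}]=u_a. \]
Since $|S\triangle a|\ne s$, the element $z$ commutes with each $\phi_{S\triangle a}$, and therefore with each $u_a$. So it commutes with the subalgebra $\mathfrak u$ generated by the $u_a$ and the $[u_a,\phi_S]$.

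We also have $[\phi_S,\phi_S]=0$. For its bracket with $\xi_A$ vanishes when $A\ne S$, because the resulting weight does not occur in $\fg_{-1}$, and when $A=S$, because the weight of $\xi_S$ is isotropic. So $[\phi_S,\phi_S]$ is orthogonal to $\fg_2=[\fg_1,\fg_1]$.

It follows that $\ad\phi_S$ preserves $\mathfrak u$, so $\mathfrak u+\C\phi_S$ is a subalgebra. It contains $\fg_{-1}$, which is generated from $\phi_S$ by the $u_a$. Hence it contains $\fg_{<0}$, and $\fg_{-n}\subseteq\mathfrak u$ because $n\ge2$. So $z$ commutes with the root space of $-\gamma$, a contradiction.
\end{proof}

Let $\mathfrak l\subset\mathfrak m$ be the ideal spanned by $\fg_{\ge2}$ and the $\xi_A$ with $|A|\ne s$. The quotient $\mathfrak m/\mathfrak l$ is abelian and odd, with basis $(\xi_S)_{S\in\mathcal S}$. The ideal $\mathfrak l$ contains no nonzero odd $z$ with $[z,z]=0$. Otherwise the lowest component of $z$, for a total order on weights compatible with addition, would contradict Proposition~\ref{square-zero}.

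\begin{lemma}\label{lie}
For each $d\ge1$ there is a constant $C_d$ such that the degree $n$ part of $H_i(\mathfrak m,X)$ vanishes for $i>n/d+C_d$. Here $X$ is formed at $\tau=1$.
\end{lemma}

\begin{proof}
On $X_S$, the element $\xi_S$ sends $e_Aw$ to $\pm e_Aw'$ for $A\subseteq S$. The elements $\xi_{A'}$ with $A'\subsetneq S$ lower the exterior degree, and the other $\xi_{A'}$ act by zero. So as an $\mathfrak m$-module, $X_S$ has a filtration whose quotients are two-dimensional modules on which only $\xi_S$ acts nontrivially. Hence $X$ has a filtration whose quotients are copies of $U(\mathfrak m/\mathfrak l)$ generated in degree $0$. By Shapiro's lemma it suffices to bound $H^i(\mathfrak l)$.

The Chevalley--Eilenberg complex of $\mathfrak l$ is $\Sym(\mathfrak l_{\mathrm{odd}}^*)\otimes\wedge^*(\mathfrak l_{\mathrm{even}}^*)$. Give auxiliary weight $1$ to the generators dual to odd elements of degree at most $d$. Give auxiliary weight $2$ to those dual to even elements of degree at most $2d$, and $3/2$ to all the others. The differential does not lower auxiliary weight.

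The part preserving auxiliary weight is the Koszul differential of the equations $[z,z]=0$, where $z$ ranges over the odd elements of degree at most $d$. These are finitely many equations in finitely many variables, with only the trivial solution. So their Koszul homology is finite-dimensional. The first page of the spectral sequence is this homology, tensored with a free algebra on generators of cohomological degree $1$ and degree greater than $d$. The bound follows.
\end{proof}

\subsection{Passage to roots of unity}

Regard $\tau$ as a variable, and let $\widetilde\fB$ be the quotient of the free algebra over $\C[\tau^{\pm1}]$ by the kernels of the quantum symmetrizers. Each weight space of $\widetilde\fB$ is free of finite rank. It specializes to the corresponding weight space of $\fB$ at all but finitely many values of $\tau$. Let $\mathfrak n\subset\fg$ be the subalgebra generated by $e_0,\dots,e_k$.

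\begin{lemma}\label{flat}
The specialization of $\widetilde\fB$ at $\tau=1$ is $U(\mathfrak n)$.
\end{lemma}

\begin{proof}
When all generators are even, this holds for an arbitrary symmetric complex Cartan matrix, by Etingof and Kazhdan \cite[Theorem~3.4, Corollary~3.5]{EK}. We reduce to that case by polarization.

Fix a weight $\gamma=\sum\gamma_i\alpha_i$. Take $\gamma_i$ even copies of the generator $e_i$, with the Cartan matrix pulled back from ours, and consider the words that use each copy once. Send such a word to the corresponding word in the $e_i$, multiplied by its Koszul sign. This identifies the weight $\gamma$ part of our free algebra with the part of the multilinear space on which $\prod S_{\gamma_i}$ acts by $\prod\operatorname{sgn}^{p(\alpha_i)}$.

The map intertwines the quantum symmetrizers. It also respects brackets and the operators $\ad f_i$, which determine the ideal defining $U(\mathfrak n)$. So the assertion in weight $\gamma$ is an isotypic component of the assertion in the even case.
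\end{proof}

The next lemma reduces a vanishing line to finitely many conditions.

\begin{lemma}\label{propagate}
Let $V$ be a finite-dimensional $\fB$-module lying in degrees $[0,\kappa]$. Suppose that $\Tor_{i_0}^\fB(\C,V)$ vanishes in degrees less than $n_0$, for some $i_0\ge1$. Then for every $j\ge0$ and $i>ji_0$, the group $\Tor_i^\fB(\C,V)$ vanishes in degrees less than $j(n_0-\kappa)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the $i_0$th syzygy in the minimal free resolution of $V$. It lies in degrees at least $n_0$. The tensor product of a free $\fB$-module with any module, on either side, is free. So for $i\ge1$,
\[ \Tor_{i+i_0}^\fB(\C,V'\otimes V\otimes V'')=\Tor_i^\fB(\C,V'\otimes\Omega\otimes V''). \]
Evaluation and coevaluation make $V$ a direct summand of $V\otimes V^*\otimes V$, and hence of $(V\otimes V^*)^{\otimes j}\otimes V$. Thus $\Tor_i^\fB(\C,V)$ is a summand of
\[ \Tor^\fB_{i-ji_0}\bigl(\C,(\Omega\otimes V^*)^{\otimes j}\otimes V\bigr). \]
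The module here lies in degrees at least $j(n_0-\kappa)$, and so does its homology.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
The module $V=X\otimes E$ is defined over $\widetilde\fB$, is free over $\C[\tau^{\pm1}]$, and lies in degrees $[0,\kappa]$. At $\tau=1$, Lemma~\ref{flat} and Shapiro's lemma identify its $\Tor$ groups with $H_*(\mathfrak m,X)$.

Apply Lemma~\ref{lie} with $d\ge2/\delta$. Choose $i_0$ so large that $n_0=d(i_0-C_d)$ satisfies $n_0-\kappa\ge i_0/\delta$. Then at $\tau=1$, the group $\Tor_{i_0}(\C,V)$ vanishes in degrees less than $n_0$.

In these degrees, the terms of the bar complex over $\widetilde\fB$ in homological degrees $i_0-1$, $i_0$, $i_0+1$ are free of finite rank. By semicontinuity, the same vanishing holds over $\fB$ for all but finitely many $\tau$.

For such $\tau$, suppose that $\Tor_i^\fB(\C,V)$ is nonzero in degree $n$, with $i\ge1$. Apply Lemma~\ref{propagate} with the largest $j$ such that $ji_0<i$. This gives $n\ge(i-i_0)/\delta$. By \eqref{shapiro}, the theorem holds with $C=i_0$.
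\end{proof}

\end{document}
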